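\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\mA}{\mathbb A}
\newcommand{\mO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\bT}{\mathbf T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Qpb}{\overline{\QQ}_p}
\newcommand{\tF}{\tilde F}
\newcommand{\Gp}{G_F^{plec}}
\newcommand{\Indp}{\mathrm{Ind}_F^{plec}}
\newcommand{\oInd}{\otimes\text{-}\mathrm{Ind}_F^{\QQ}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\nc}{\mathrm{nc}}
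\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{The plectic conjecture for Hilbert modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the plectic conjecture of Nekov\'a\v r--Scholl for Hilbert modular varieties. For every totally real field and every prime $p$, the Galois action on their $p$-adic \'etale cohomology extends canonically to the full plectic Galois group, integrally and in the derived category. As a consequence, the theorem of Jiang--Pan on Hecke eigenspaces in completed cohomology holds for all irreducible Galois representations and without passing to locally analytic vectors, and its tensor factorization has an integral form.
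\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a totally real field $F$ of degree $d\geq2$. Put $\mathrm G=\mathrm{Res}_{F/\QQ}\GL_2$, with centre $\mathrm Z$, and write $\Sh_K$ for the Hilbert modular variety over $\QQ$ of neat level $K\subset\mathrm G(\mA_f)$. Its cohomology will always be taken over $\overline\QQ$.

A cuspidal eigenform with Galois representation $\rho$ contributes copies of the tensor induction $\oInd\rho$ to the middle cohomology of $\Sh_K$, by Brylinski--Labesse \cite{BL} and Nekov\'a\v r \cite{Nek}. This representation of $G_\QQ$ extends to a representation $\Indp\rho$ of the plectic Galois group
\[\Gp=\mathrm{Aut}_F(F\otimes_\QQ\overline\QQ)\cong G_F^d\rtimes S_d.\]
The plectic conjecture of Nekov\'a\v r--Scholl \cite[Conj.~6.1]{NS} predicts that $\Gp$ acts already on the complex which computes the cohomology. See \cite{LH2} and \cite[Conj.~5.2.2]{Jia} for formulations in the non-compact case.

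The closest earlier result is due to Jiang and Pan \cite[Th.~1.1, Th.~1.5]{JP}, and concerns Emerton's completed cohomology
\[\tilde H^i(K^p)=\varprojlim_n\varinjlim_{K_p}H^i(\Sh_{K^pK_p},\ZZ/p^n).\]
Suppose that $\rho:G_F\to\GL_2(\Qpb)$ is strongly irreducible and has distinct Hodge--Tate--Sen weights at some embedding of $F$. They construct an action of $\Gp$ on the locally analytic vectors of $\tilde H^d(K^p)[1/p]$, localized at $\rho$. From it they deduce that $\oInd\rho$ is a tensor factor of the locally analytic $\rho$-eigenspace, and that $\rho$ does not occur below the middle degree. Our main theorem gives the action in general.

\begin{thm}\label{thm:A}
Let $K$ be neat, and let $\cL$ be a finitely generated $\ZZ_p$-module with a continuous action of $K$ that is trivial on $K\cap\mathrm Z(\QQ)$. The morphism
\[R\Gamma_c(\Sh_K,\cL)\to R\Gamma(\Sh_K,\cL)\]
of complexes of $G_\QQ$-modules has a canonical lift to the derived category of continuous $\Gp$-modules. The lift is functorial in $\cL$ and compatible with change of level and with Hecke correspondences. The same holds for the complex computing the intersection cohomology of the minimal compactification with coefficients in $\cL[1/p]$.

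In particular, for every $i$ the action of $G_\QQ$ on $\tilde H^i(K^p)$ extends to an action of $\Gp$ commuting with $\mathrm G(\QQ_p)$ and the Hecke operators.
\end{thm}

The precise form, Theorem \ref{thm:main}, characterizes the lift and shows that the action on cohomology is unramified and satisfies the Eichler--Shimura relation away from $p$ and the level.

Let $S$ be a finite set of places containing those above $p$, outside which $K^p$ is hyperspecial. A representation $\rho$ unramified outside $S$ defines a character $\lambda_\rho$ of the spherical Hecke algebra over $\ZZ_p$ away from $S$. Let $\TT$ be the big Hecke algebra of tame level $K^p$.

\begin{thm}\label{thm:B}
Let $\rho:G_F\to\GL_2(\Qpb)$ be irreducible and unramified outside $S$.
\begin{enumerate}
\item There are a representation $\Pi(\rho)$ of $\mathrm G(\QQ_p)$ and a $\Gp\times\mathrm G(\QQ_p)$-equivariant isomorphism
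\[(\tilde H^d(K^p)\otimes_{\ZZ_p}\Qpb)[\lambda_\rho]\cong\Indp\rho\otimes_{\Qpb}\Pi(\rho).\]
\item $\tilde H^i(K^p)_{\ker\lambda_\rho}=0$ for $i<d$.
\end{enumerate}
Moreover, let $\fm\subset\TT$ be a maximal ideal whose residual representation is absolutely irreducible, and let $\rho_\fm:G_F\to\GL_2(\TT_\fm)$ be the associated lift.
\begin{enumerate}\setcounter{enumi}{2}
\item There are a $\TT_\fm[\mathrm G(\QQ_p)]$-module $\Pi_\fm$ and an equivariant isomorphism
\[\tilde H^d(K^p)_\fm\cong\Indp\rho_\fm\otimes_{\TT_\fm}\Pi_\fm.\]
Likewise $\Indp\rho_\fm$ is a tensor factor of every $H^d(\Sh_{K^pK_p},\ZZ/p^n)_\fm$.
\end{enumerate}
\end{thm}

\begin{rmk}
Parts (1) and (2) contain \cite[Th.~1.1]{JP}. They also cover induced representations, representations with finite image, and representations whose Sen weights coincide at every embedding. For $p$ odd and non-solvable residual image, (2) also follows from Caraiani--Tamiozzo \cite{CT}.
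\end{rmk}

\begin{rmk}
Local pieces of the plectic symmetry were known. Nekov\'a\v r \cite{Nek} constructed partial Frobenii at completely split primes $\ell\neq p$, and this was generalized by Lee \cite{Lee} and by Daniels--van Hoften--Kim--Zhang \cite{DHKZ}. Li-Huerta proved analogues of the conjecture over function fields and for local Shimura varieties \cite{LH1,LH2}.
\end{rmk}

\begin{rmk}
Unramifiedness is proved here for the cohomology groups. We do not descend the complex itself to the quotient of $\Gp$ unramified outside $S$, as the formulation in \cite{Jia} asks, and we do not discuss cup products.
\end{rmk}

We now outline the proof. The general plan is that of \cite{JP}: define the action on a dense supply of classical classes, where it is forced, and control it by geometric operators. We apply this plan to
\[\Pi=\varinjlim_KH^d(\Sh_K,\QQ_p/\ZZ_p),\]
the limit being over \emph{all} levels, and use partial Frobenii in place of partial Sen operators. We show that $\Pi$ is covered by non-CM cusp forms of a single weight. Partial Frobenii then give an action of $G_{\tF}^d$, where $\tF$ is the Galois closure of $F$.

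Two difficulties remain. The first is to reach the other elements $\sigma\in\Gp$, for instance the transpositions. Matrix identities show that $a\sigma$ is integral for all $a$ in an ideal $I$ which cuts out the locus where $\rho|_{G_{\tF}}$ is reducible. We prove a Hartogs-type statement which removes the factor $a$. We add level at two auxiliary primes, as in the method of Taylor--Wiles \cite{TW}. Global units force the reducible locus to behave as if it had codimension two in the direction of the diamond operators; compare the use of units by Skinner--Wiles \cite{SW}. There are enough units when $d\geq3$, and for $d=2$ the step is not needed.

The second difficulty is to pass from one cohomology group to the complex. We prove that cohomology with Steinberg coefficients vanishes below degree $d$. It follows that the cohomology complex of the full tower has no morphisms, of any degree, to its cohomology groups below degree $d$. Every smooth symmetry of $\Pi$ therefore lifts uniquely to the complex. The same vanishing result handles the boundary.

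Section \ref{sec:gal} contains the Galois-theoretic input, and Section \ref{sec:plec} the formal properties of plectic modules. The cohomology is studied in Section \ref{sec:coh}.

Notation: We regard $F\subset\tF$ as subfields of $\overline\QQ$, and $G_k$ is the absolute Galois group of a field $k$. Galois representations are continuous, $\varepsilon$ is the $p$-adic cyclotomic character, $\Fr_v$ is a geometric Frobenius, and $\Art$ is the Artin map. For a finite group $\Delta$ we put $[\Delta]=\sum_{\delta\in\Delta}\delta$. Locally constant functions are denoted by $C^\infty$.

\section{Galois representations}\label{sec:gal}

In this section we introduce the elements which generate the ideal $I$, and choose auxiliary primes at which $I$ is large.

\subsection{Two matrix identities}
For $x,y,z$ in an algebra with a trace function, put
\begin{equation}\label{eq:ef}
\begin{gathered}
t=t(x,y,z)=\tr(xyz)-\tr(xzy),\qquad(e_0,e_1,e_2,e_3)=(1,x,y,z),\\
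f_1=yz-zy,\quad f_2=zx-xz,\quad f_3=xy-yx,\quad f_0=2t-xf_1-yf_2-zf_3.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:matrix}
Let $A$ be a commutative ring, and let $s\in M_2(A)\otimes_AM_2(A)$ exchange the two factors of $A^2\otimes_AA^2$. For $x,y,z,g\in M_2(A)$,
\[tg=\sum_{k=0}^3\tr(gf_k)e_k,\qquad ts=\sum_{k=0}^3e_k\otimes f_k.\]
If $A$ is a field, every absolutely irreducible subgroup of $\GL_2(A)$ contains $x,y,z$ with $t\neq0$.
\end{lem}

\begin{proof}
The form $t$ is trilinear and $t(E_{11},E_{12},E_{21})=1$. With Burnside's theorem this gives the last claim. The identities are polynomial over $\ZZ$, so we may assume $A=\CC$ and $t\ne0$. For $k\geq1$ and all $j$ we have $\tr(e_jf_k)=t\delta_{jk}$. Hence $(e_k)$ is a basis, and its dual basis for the trace form satisfies $te_k^*=f_k$ for $k\geq1$. Now $s=\sum E_{ij}\otimes E_{ji}=\sum e_k\otimes e_k^*$. Multiplying the two factors gives $\sum e_ke_k^*=2$, so $te_0^*=f_0$. Both identities follow.
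\end{proof}

\subsection{A ramification bound}
The following bound is of a familiar kind, going back to Fontaine \cite{Fon}. We include a proof because we need it for all $p$.

\begin{lem}\label{lem:ram}
Let $k\subset k'$ be finite extensions of $\QQ_p$, and let $h,n\geq1$. There is an integer $e\geq1$ with the following property. Let $T$ be a $G_k$-stable lattice in a $\QQ_p$-representation of any dimension which is semistable over $k'$, with Hodge--Tate weights in $[-h,h]$. Then for each $u\in\mO_k^\times$, some element of $G_k$ with image $\Art(u^e)$ in $G_k^{\mathrm{ab}}$ acts trivially on $T/p^nT$.
\end{lem}

\begin{proof}
Taking $p^{n-1}$-th powers reduces us to $n=1$. We may assume $\mu_p\subset k'$, so that Tate twists do not change $T/pT$ over $k'$. Let $k_\infty=k'(\varpi^{1/p^\infty})$ for a uniformizer $\varpi$, and identify $G_{k_\infty}$ with $G_{\mathbf E}$, where $\mathbf E=\kappa((X))$ and $\kappa$ is the residue field of $k'$. By Kisin \cite[Cor.~1.3.15, Lem.~2.1.15]{Kis}, a Tate twist of $T$ has height at most $2h$. So there are an integer $c$ depending only on $k'$ and $h$, and $A,B\in M_r(\kappa[[X]])$ with $AB=X^c$, such that
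\[T/pT\cong\{x\in(\mathbf E^{\mathrm{sep}})^r:x^{(p)}=xA\}\]
as $G_{\mathbf E}$-modules. Here $x^{(p)}$ is the row of $p$-th powers. The solutions are integral, and $X^cx=x^{(p)}B$ shows that a non-zero solution has a coordinate dividing $X^c$.

Let $\mathbf M$ be the field generated by the solutions. Suppose that $\mathbf M'/\mathbf E$ is finite and that $\eta:\mO_{\mathbf M}\to\mO_{\mathbf M'}/X^{2c+1}$ is a $\kappa[[X]]$-algebra map. For a solution $x$, lift $\eta(x)$ to $y\in\mO_{\mathbf M'}^r$ and write $y^{(p)}-yA=X^{2c+1}b$. Then $y+X^{c+1}z$ is a solution if
\[z=bB+X^{p(c+1)-2c-1}z^{(p)}B,\]
and such a $z\in\mO_{\mathbf M'}^r$ exists by iteration. Distinct $x$ have distinct images $\eta(x)$ modulo $X^{c+1}$. So $\mathbf M'$ contains all $p^r$ solutions, and $\mathbf M$ embeds in $\mathbf M'$. This is Fontaine's property $(P_{2c+1})$. By \cite[Prop.~1.5]{Fon}, the upper ramification group $G_{\mathbf E}^{2c+2}$ acts trivially on $T/pT$.

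This group does not depend on $T$. By local class field theory its image has finite index in the inertia subgroup of $G_{\mathbf E}^{\mathrm{ab}}$. The latter maps onto a subgroup of finite index in the inertia subgroup of $G_k^{\mathrm{ab}}$. Indeed, $k_\infty k'^{\mathrm{ur}}\cap k'^{\mathrm{ab}}$ is finite over $k'^{\mathrm{ur}}$ by Kummer theory, and the norm $\mO_{k'}^\times\to\mO_k^\times$ has open image.
\end{proof}

\subsection{Auxiliary primes}
Fix a finite set $S$ of finite places of $F$ containing those above $p$, a finite extension $F'_v/F_v$ for each $v\in S$, and integers $h,n\geq1$.

\begin{prop}\label{prop:aux}
Suppose that $d\geq3$. There are distinct finite places $w_1,w_2\notin S$ and quotients $\Delta_i$ of $(\mO_F/w_i)^\times$ with the following property. Let $(\rho_j,\chi_{1j},\chi_{2j})_j$ be any finite family of representations $\rho_j:G_F\to\GL_2(\Qpb)$ and characters $\chi_{ij}$ of $\Delta_i$ such that:
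\begin{itemize}
\item for $v\mid p$, $\rho_j$ is semistable over $F'_v$ with Hodge--Tate weights in $[-h,h]$;
\item for the other $v\in S$, the inertia group of $F'_v$ acts unipotently;
\item outside $S\cup\{w_1,w_2\}$, inertia acts unipotently;
\item on inertia at $w_i$, the semisimplification of $\rho_j$ is $(\chi_{ij}\oplus\chi_{ij}^{-1})\circ\Art^{-1}$.
\end{itemize}
Let $A\subset\prod_j\Qpb$ be the $\ZZ_p$-algebra generated by the elements $\sT(g)=(\tr\rho_j(g))_j$ and the images of $\Delta_1,\Delta_2$. Let $I$ be its ideal generated by $\sT(xyz)-\sT(xzy)$ for $x,y,z\in G_{\tF}$. Then $[\Delta_1],[\Delta_2]\in I+p^nA$.
\end{prop}

\begin{proof}
Given such a family, let $\mathcal E$ be the $\ZZ_p$-span of the image of $G_F$ in $\prod_jM_2(\Qpb)$. Under left multiplication it is a lattice in a $\QQ_p$-subrepresentation of a sum of the $\rho_j$. Let $\mathcal U\subset G_{\tF}^{\mathrm{ab}}$ be the image of the kernel of $G_{\tF}\to(\mathcal E/p^n)^\times$. Modulo $I$, the function $\sT$ on $G_{\tF}$ is unchanged when its argument is multiplied by a commutator. Hence $\sT\bmod(I+p^nA)$ factors through $G_{\tF}^{\mathrm{ab}}/\mathcal U$.

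If $\gamma$ is unipotent in every $\rho_j$, then $\gamma^{p^n}=1+p^n(\gamma-1)$ in $\mathcal E$. Together with Lemma \ref{lem:ram}, this gives an even integer $e$, depending only on $S$, $(F'_v)$, $h$ and $n$, such that $\Art_{\tilde v}(u^e)\in\mathcal U$ for all $u\in\mO_{\tF}^\times$ and all places $\tilde v\nmid w_1w_2$ of $\tF$.

We now choose the primes. Let $H=\Gal(\tF/F)$. Any proper subset of the conjugates of a Minkowski unit of $\tF$ is multiplicatively independent. Since $H$ has index $d\geq3$ in $\Gal(\tF/\QQ)$, we obtain units $u_1,u_2$ such that the $2|H|$ elements $\sigma u_i$, $\sigma\in H$, are independent. By Kummer theory \cite{Rib}, the Galois group over $\tF(\mu_{p^\infty})$ of all their $p$-power roots contains $p^c\ZZ_p(1)^{2|H|}$ for some $c$. Choose $m$ with $p^m\geq ep^{c+n+1}$. Chebotarev's theorem gives primes $\tilde w_1,\tilde w_2$ of $\tF$, not above $S$, lying over distinct rational primes that split completely in $\tF(\mu_{p^{m+n}})$, such that in $(\mO_{\tF}/\tilde w_i)^\times\otimes\ZZ/p^{m+n}$
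\begin{itemize}
\item $u_i$ generates a subgroup of index $p^c$;
\item the other $2|H|-1$ elements $\sigma u_{i'}$ are trivial.
\end{itemize}
Let $w_i$ lie below $\tilde w_i$, and put $\Delta_i=(\mO_F/w_i)^\times\otimes\ZZ/p^m$.

Fix $i$ and put $u=u_i^e$. At a place $\tilde w\neq\tilde w_i$ above $w_1w_2$, the unit $u$ is a local $p^{m+n}$-th power, and the $p^m$-th power of an inertia element is unipotent. So $\Art_{\tilde w}(u)\in\mathcal U$. The product formula now gives $\Art_{\tilde w_i}(u)\in\mathcal U$. Let $\delta\in\Delta_i$ be the class of $u$ modulo $\tilde w_i$. Evaluating $\sT$ on an inertia element lifting $\Art_{\tilde w_i}(u)$, we find $\delta+\delta^{-1}\equiv2$, that is, $(\delta-1)^2\in I+p^nA$. The order $q$ of $\delta$ is divisible by $p^{n+1}$, and $[\Delta_i]$ is a multiple of
\[1+\delta+\dots+\delta^{q-1}\equiv q+\tbinom q2(\delta-1)\equiv0\pmod{(\delta-1)^2,\ p^n}.\qedhere\]
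\end{proof}

\section{Plectic modules}\label{sec:plec}

This section is formal. We explain how to recognize a plectic induction, and how to transport a group action along a universal morphism.

\subsection{Plectic induction}
Let $\Sigma$ be the set of embeddings $F\to\overline\QQ$, and extend each $\tau\in\Sigma$ to $\tilde\tau\in G_\QQ$. This identifies $\Gp$ with $G_F^\Sigma\rtimes S_\Sigma$; see \cite[\S3.1]{JP}. We write $g\mapsto g_\tau$ for the inclusion of the $\tau$-th factor, also on group rings, and $s_{\tau\tau'}$ for a transposition. An element $\phi\in G_{\tF}\subset G_\QQ$ becomes $\prod_\tau(\tilde\tau^{-1}\phi\tilde\tau)_\tau$. For $\rho:G_F\to\GL_2(A)$, the plectic induction $\Indp\rho$ is $\bigotimes_\tau A^2$, with $g_\tau$ acting on the $\tau$-th factor and $S_\Sigma$ permuting the factors. Its restriction to $G_\QQ$ is $\oInd\rho$.

\begin{dfn}\label{dfn:type}
Let $A$ be a commutative ring and $\sT:G_F\to A$ a function. Extend it linearly to $A[G_F]$ and use it as the trace in \eqref{eq:ef}. An $A[\Gp]$-module is \emph{of type $\sT$} if the relations
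\begin{equation}\label{eq:type}
t\,g_\tau=\sum_k\sT(gf_k)(e_k)_\tau,\qquad t\,s_{\tau\tau'}=\sum_k(e_k)_\tau(f_k)_{\tau'}
\end{equation}
hold on it for all $x,y,z,g\in G_F$ and $\tau\neq\tau'$.
\end{dfn}

By Lemma \ref{lem:matrix}, $\Indp\rho$ is of type $\tr\rho$. Here is a converse.

\begin{lem}\label{lem:morita}
Let $A$ be local, and let $\rho:G_F\to\GL_2(A)$ be absolutely irreducible over the residue field. Every module $M$ of type $\tr\rho$ is naturally isomorphic to
\[\Indp\rho\otimes_A\Hom_{A[\Gp]}(\Indp\rho,M).\]
\end{lem}

\begin{proof}
Choose $x,y,z$ with $t\in A^\times$. The first relation is linear in $g$, so each copy of $A[G_F]$ acts through its quotient $M_2(A)$. Thus $M$ is a module over $M_2(A)^{\otimes\Sigma}=\End_A(\Indp\rho)$. By the second relation the transpositions also act through this algebra. Now apply Morita equivalence.
\end{proof}

\subsection{A lifting lemma}
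For a locally profinite group $\cG$, a \emph{smooth module} is a $\ZZ_p[\cG]$-module with open stabilizers. We write $D^b(\cG)$ for the bounded derived category of smooth modules, and $\Hom_\cG$ for morphisms in it. Let $\Gamma$ be a second countable profinite group.

\begin{lem}\label{lem:transport}
Let $Y\in D^b(\cG\times\Gamma)$ and let $M$ be a smooth $\cG$-module. Suppose that $\Hom_\cG(Y,M'[k])=0$ for all $k<0$ and all direct sums $M'$ of copies of $M$.
\begin{enumerate}
\item Let $N$ be a smooth $\cG\times\Gamma$-module which, over $\cG$, is a direct summand of some $M'$. Then $\Hom_{\cG\times\Gamma}(Y,N[k])=0$ for $k<0$, and $\Hom_{\cG\times\Gamma}(Y,N)\to\Hom_\cG(Y,N)$ is injective.
\item Suppose that $\kappa\in\Hom_\cG(Y,M)$ induces a bijection $\Hom_\cG(M,M')\to\Hom_\cG(Y,M')$ for all $M'$. Then $M$ has a unique structure of smooth $\cG\times\Gamma$-module for which $\kappa$ lifts to $D^b(\cG\times\Gamma)$, and the lift is unique.
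\end{enumerate}
\end{lem}

\begin{proof}
The exact functor $C^\infty(\Gamma,-)$ is right adjoint to restriction to $\cG$. As a $\cG$-module, $C^\infty(\Gamma,N)$ is a direct sum of copies of $N$, and the unit $N\to C^\infty(\Gamma,N)$ is split by evaluation at $1$. So its cokernel $N_1$ again satisfies the condition in (1), and there is an exact sequence
\[\Hom_{\cG\times\Gamma}(Y,N_1[k-1])\to\Hom_{\cG\times\Gamma}(Y,N[k])\to\Hom_\cG(Y,N[k]).\]
Since $Y$ is bounded, (1) follows by ascending induction on $k$.

For (2), let $u:Y\to C^\infty(\Gamma,M)$ be adjoint to $\kappa$. Over $\cG$ we have $u=a\kappa$ for a unique $a:M\to C^\infty(\Gamma,M)$, and $a$ is a section of evaluation at $1$. An element $\gamma\in\Gamma$ defines an automorphism of $Y$ in $D^b(\cG)$, and $\kappa\gamma=\gamma_M\kappa$ for a unique $\gamma_M\in\End_\cG(M)$. This proves that the action is unique. From $\gamma u=u\gamma$ we get $\gamma a=a\gamma_M$. Hence $a(M)$ is $\Gamma$-stable, which gives $M$ a smooth action. The composite of $u$ with the projection to $C^\infty(\Gamma,M)/a(M)$ vanishes over $\cG$, so it vanishes by (1). Thus $u$ factors through $a(M)$. This is the required lift, and it is unique by (1).
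\end{proof}

\section{Cohomology of Hilbert modular varieties}\label{sec:coh}

We first state the main theorem for the whole tower. We then construct the action on $\Pi$ and lift it to the complex.

\subsection{Main result}
We normalize the canonical models as in \cite[\S4.1]{JP}. Thus the representation attached to a system of Hecke eigenvalues sends $\Fr_v$ to an element with characteristic polynomial $X^2-T_vX+\mathrm{Nm}(v)S_v$.

The group $\cG=\mathrm G(\mA_f)/\overline{\mathrm Z(\QQ)}$ acts on $\varprojlim\Sh_K$. A \emph{level} is a neat open compact subgroup $K\subset\mathrm G(\mA_f)$, and a bar denotes the image of a subgroup in $\cG$. The tower is a $\bar K$-torsor over $\Sh_K$. Its compactly supported, ordinary and boundary cohomology with coefficients in $\QQ_p/\ZZ_p$ form a distinguished triangle
\begin{equation}\label{eq:triangle}
C_c\to C\to C_\partial\to C_c[1]\qquad\text{in }D^b(\cG\times G_\QQ),
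\end{equation}
and $\Pi=H^d(C)$. For a finite smooth $\bar K$-module $\cL$ with Pontryagin dual $\cL^\vee$,
\begin{equation}\label{eq:finite}
R\Gamma(\Sh_K,\cL)=R\Hom_{\bar K}(\cL^\vee,C),
\end{equation}
and similarly for $R\Gamma_c$ and $R\Gamma_\partial$. For $\cL$ as in Theorem \ref{thm:A} one uses the system $(\cL/p^n)_n$. As usual, complexes of continuous $\ZZ_p$-representations are understood as complexes of such inverse systems.

Class field theory gives a map $z:G_F\to\mathrm Z(\mA_f)/\overline{\mathrm Z(\QQ)}\subset\cG$ sending geometric Frobenii to uniformizers. We put $\mathsf D(g)=\varepsilon(g)^{-1}z(g)$.

\begin{thm}\label{thm:main}
The triangle \eqref{eq:triangle} is the restriction of a distinguished triangle in $D^b(\cG\times\Gp)$. The resulting action of $\Gp$ on each $H^i(\Sh_K,\cL)$ has the following properties.
\begin{enumerate}
\item The operators $\sT(g)=g_\tau+\mathsf D(g)g_\tau^{-1}$, $g\in G_F$, are independent of $\tau$ and commute with each other and with $\Gp$. Over the ring which they generate, $H^i(\Sh_K,\cL)$ is of type $\sT$.
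\item Suppose that $v\nmid p$, that $K=K^v\GL_2(\mO_{F_v})$, and that $\GL_2(\mO_{F_v})$ acts trivially on $\cL$. Then $g_\tau$ acts trivially for $g$ in an inertia group at $v$, and $\sT(\Fr_v)=T_v$.
\end{enumerate}
These properties determine the lift of $C\to C_\partial$ up to unique isomorphism.
\end{thm}

Theorem \ref{thm:A} follows by applying \eqref{eq:finite} to injective resolutions of the lifts. For intersection cohomology, recall that the boundary of the minimal compactification is finite. So the complex in question is the fibre of $R\Gamma\to\tau_{\geq d}R\Gamma_\partial$.

To prove (2) we must keep the level fixed at one place. Throughout, $J$ is either the trivial group or $\GL_2(\mO_{F_v})$ for one $v\nmid p$, and a \emph{$J$-level} is a level which has $J$ as a direct factor. Auxiliary primes are always chosen away from this $v$. For a $J$-level $K$ put $C^J=R\Gamma(\bar J,C)\in D^b(\bar K/\bar J)$. Since $\Sh_K(\CC)$ has the homotopy type of a finite complex, $C^J$ is represented by a bounded complex of finite sums of copies of $C^\infty(\bar K/\bar J,\QQ_p/\ZZ_p)$.

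We will use Chevalley's theorem \cite{Chv}: a subgroup of finite index in $\mO_F^\times$ contains a congruence subgroup whose modulus avoids any given finite set of places.

\subsection{A vanishing result}
Call a prime $\ell\nmid6p$ \emph{good} for $K$ if it splits completely in $F$ and $K=K^\ell K_\ell$ with $K_\ell=\GL_2(\mO_F\otimes\ZZ_\ell)$. Since $\tF$ is totally real, there are infinitely many good primes $\ell\equiv-1\pmod{p^n}$ for every $n$. Let $K_0(\ell)\subset K$ consist of the elements that are upper triangular modulo $\ell$. Put
\[\St_\ell=\bigotimes_{v\mid\ell}\ZZ[\PP^1(\mO_F/v)]/\ZZ,\]
where $\ZZ$ is embedded as the constants. Its dual $\St_\ell^*\subset\ZZ[\PP^1(\mO_F/\ell)]$ is the tensor product of the submodules of degree zero. If $\ell\equiv-1\pmod{p^n}$, the inclusion of the constants factors as
\begin{equation}\label{eq:factor}
\ZZ/p^n\to\St_\ell^*/p^n\to(\ZZ/p^n)[\PP^1(\mO_F/\ell)].
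\end{equation}
On cohomology this composite induces the pullback to level $K_0(\ell)$.

\begin{prop}\label{prop:St}
Let $\ell$ be good for $K$, and let $\cL$ be as in Theorem \ref{thm:A}, with $K_\ell$ acting trivially. Then
\[H^i(\Sh_K,\St_\ell\otimes\cL)=0\ \text{ for }i<d,\qquad H^i_c(\Sh_K,\St_\ell^*\otimes\cL)=0\ \text{ for }i>d.\]
\end{prop}

The use of Artin vanishing on affine strata follows \cite{Boy,CT,YZ}. The local computation is an elementary instance of the tilting property of central sheaves found in \cite{AB}.

\begin{proof}
By passage to the limit and Poincar\'e duality, it suffices to prove the first statement for finite $\cL$. Each component of $\Sh_K(\CC)$ is represented by an ad\`ele trivial at $\ell$. After two successive finite Galois coverings it becomes $\Gamma(m)\backslash\mathfrak H^d$ and $\cL$ becomes constant. Here $\Gamma(m)\subset\SL_2(\mO_F)$ is a principal congruence subgroup, with $m\geq4$ prime to $\ell$. By Hochschild--Serre and d\'evissage, it is enough to treat this quotient with $\cL=\FF_p$.

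Let $X$ over $W(\overline\FF_\ell)$ be the corresponding component of the moduli scheme of Hilbert--Blumenthal abelian varieties $A$, and let $j:X\to X^*$ be its minimal compactification \cite{Cha}. A subscript $s$ denotes the special fibre. The sheaf $\mathcal S$ defined by $\St_\ell/p$ on the generic fibre is built from the sets of lines in the groups $A[v]$. Its cohomology is that of $\mathcal P=R\Psi Rj_*\mathcal S$ on $X_s^*$. We have $\mathcal P[d]\in{}^pD^{\geq0}$, because $Rj_*$ is left $t$-exact and $R\Psi$ is $t$-exact \cite[Cor.~4.5]{Ill94}.

For a set $T$ of places above $\ell$, let $Z_T\subset X_s$ be the locus where $A[v^\infty]$ is supersingular exactly for $v\in T$. It is smooth of dimension $d-|T|$ \cite{GO}. We enlarge $Z_\emptyset$ by adding the cusps. All these strata are then affine. For $Z_\emptyset$ this holds because the Hodge bundle $\bigotimes_v\omega_v$ is ample on $X_s^*$ and $Z_\emptyset$ is the non-vanishing locus of the Hasse invariant. For $T\neq\emptyset$ the closure of $Z_T$ avoids the cusps, and $\omega_v$ is torsion on it for $v\in T$. So $\bigotimes_{v\notin T}\omega_v$ is ample on the closure, and $Z_T$ is the non-vanishing locus of the product of the remaining partial Hasse invariants.

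By Artin vanishing \cite[\S4.1]{BBD}, it suffices to show that $\mathcal P[d]|_{Z_T}\in{}^pD^{\geq0}$ for all $T$. This is clear for the open stratum. For the others we show that $\mathcal P|_{Z_T}$ is a local system placed in degree $|T|$.

Consider first the modular curve $Y$ of level $m$, the map $f:Y_0(\ell)\to Y$, and $\mathcal S_Y=f_*\FF_p/\FF_p$. The complex $R\Psi\mathcal S_Y$ is the cone of $\FF_p\to f_*R\Psi\FF_p$. The curve $Y_0(\ell)$ is semistable. Over the ordinary locus it is smooth and consists of two homeomorphic copies of that locus. Over a supersingular point it has a single point, which is a node. Hence $R\Psi\mathcal S_Y$ is a local system in degree $0$ on the ordinary locus, and its supersingular stalks lie in degree $1$.

Let $\mathcal I\to X\times\prod_{v\mid\ell}Y$ be the scheme of isomorphisms $A[v]\cong E_v[\ell]$, $v\mid\ell$, of finite flat group schemes, where the $E_v$ are the universal elliptic curves. Both projections are smooth along $\mathcal I_s$. This follows from Serre--Tate theory and the fact that any deformation of the $\ell$-torsion of a Barsotti--Tate group extends to a deformation of the group \cite[Th.~4.4]{Ill85}. The polarization imposes no condition, since each $A[v^\infty]$ has height $2$ and dimension $1$. Every such group over $\overline\FF_\ell$ comes from an elliptic curve, so $\mathcal I_s\to X_s$ is surjective. On the generic fibre of $\mathcal I$, the pullbacks of $\mathcal S$ and $\boxtimes_v\mathcal S_Y$ agree. By smooth base change and the K\"unneth formula \cite[Th.~4.7]{Ill94}, so do the pullbacks of $\mathcal P$ and $\boxtimes_vR\Psi\mathcal S_Y$ to $\mathcal I_s$. This proves the claim.
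\end{proof}

Let $\partial_K$ be the Borel--Serre boundary of $\Sh_K(\CC)$. It is a closed oriented manifold of dimension $2d-1$.

\begin{lem}\label{lem:top}
In the limit over $J$-levels, with coefficients in $\QQ_p/\ZZ_p$, we have $H^i(\partial_K)=0$ for $i>0$. Moreover $H^i_c(\Sh_K)=H^i(\Sh_K)$ for $i\geq d$, and these groups vanish for $i>d$.
\end{lem}

\begin{proof}
Each component of $\partial_K$ is aspherical. Its fundamental group is an extension of a torsion-free subgroup $U\subset\mO_F^\times$ of finite index by a lattice $\Lambda\subset F$. By Chevalley's theorem, passing to a small enough normal $J$-level replaces $U$ and $\Lambda$ by subgroups of $U^p$ and $p\Lambda$. This kills $H^a(U,H^b(\Lambda,\FF_p))$ for $a+b>0$, and the first two claims follow. By \eqref{eq:factor} and Proposition \ref{prop:St}, pullback to $K_0(\ell)$ kills $H^i_c(\Sh_K,\ZZ/p^n)$ if $i>d$ and $\ell\equiv-1\pmod{p^n}$ is good. This gives the last claim.
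\end{proof}

We will use the following observation twice. For $X\in D^b(\cG)$ and a smooth module $N$,
\begin{equation}\label{eq:loc}
R\Hom_{\bar K}(X,N)\in D^{\geq a}\text{ for all levels }K\quad\Longrightarrow\quad R\Hom_\cG(X,N)\in D^{\geq a}.
\end{equation}
To see this, tensor $X$ with the resolution $\ZZ_p[(\cG/\bar K)^{\bullet+1}]$ of $\ZZ_p$. Its terms are sums of compact inductions from images of levels.

\begin{prop}\label{prop:orth}
Let $N$ be a direct sum of copies of $H^j(C)$, with $j<d$. Then $R\Hom_{\bar K}(C^J,N)=0$ for every $J$-level $K$, and $R\Hom_\cG(C,N)=0$.
\end{prop}

\begin{proof}
For a completely split prime $\ell\nmid6p$, put $Q_v=\GL_2(\mO_F/v)$ and $Q=\prod_{v\mid\ell}Q_v$. Let $B_v\subset Q_v$ be the Borel subgroup, and let $U_\ell$ be the kernel of $\GL_2(\mO_F\otimes\ZZ_\ell)\to Q$. Call a level $K'$ \emph{$\ell$-small} if $\ell$ is good for it and all elements of $K'\cap\mathrm Z(\QQ)$ are $\equiv1\pmod\ell$. By Chevalley's theorem, every $J$-level for which $\ell$ is good contains an $\ell$-small $J$-level. For such a $K'$ put $K''=K'^\ell U_\ell$. Then $\Sh_{K''}\to\Sh_{K'}$ is a $Q$-torsor, and
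\[\bar K'/\bar U_\ell=H\times Q,\qquad H=\bar K''/\bar U_\ell.\]

Consider the element
\[\eta_\ell=\prod_{v\mid\ell}\bigl((\ell+1)[B_v]-[Q_v]\bigr)\in\ZZ[Q].\]
Right multiplication by $\eta_\ell$ on $\ZZ[Q]$ factors through $\St_\ell$. Since $U_\ell$ is pro-$\ell$, the group $H^j(C)^{U_\ell}$ is the limit of $H^j(\Sh_{K'},\ZZ[Q]\otimes\QQ_p/\ZZ_p)$ over $\ell$-small levels. So it is killed by $\eta_\ell$, by Proposition \ref{prop:St}. Let $N'$ be $N[p]$ or $N/pN$. As taking $U_\ell$-invariants is exact, $\eta_\ell$ kills $N'^{U_\ell}$. If $\ell\equiv-1\pmod p$, this says that $[Q]$ kills $N'^{U_\ell}$. The corestriction from $\bar K''$ to $\bar K'$ is the composite
\[H^i(H,N'^{U_\ell})\xrightarrow{[Q]}H^i(H,(N'^{U_\ell})^Q)\xrightarrow{\mathrm{inf}}H^i(H\times Q,N'^{U_\ell}),\]
and is therefore zero.

Hence the groups $H^i(\bar K',N')$, indexed by the $J$-levels $K'\subset K$, form a pro-zero system under corestriction. Consequently
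\[R\Hom_{\bar K}(C^\infty(\bar K/\bar J,\ZZ_p),N')=R\varprojlim R\Gamma(\bar K',N')=0.\]
Since $R\Hom_{\ZZ_p}(\FF_p,N)$ has cohomology $N[p]$ and $N/pN$, it follows that
\[R\Hom_{\bar K}(C^\infty(\bar K/\bar J,A),N)=0\]
for $A=\FF_p$, and then for $A=\ZZ/p^n$ and $A=\QQ_p/\ZZ_p$. This proves the first claim. The second follows from \eqref{eq:loc}.
\end{proof}

By Lemma \ref{lem:top}, $C_\partial$ is a module placed in degree $0$.

\begin{prop}\label{prop:bdry}
Let $N$ be a direct sum of copies of $C_\partial$. Then $\Hom_\cG(C_c,N[k])=0$ for $k\leq0$.
\end{prop}

\begin{proof}
By \eqref{eq:loc} we may replace $\cG$ by $\bar K$. Let $A$ be the corresponding sum of copies of $\QQ_p/\ZZ_p$. The cellular cochains of $\partial_K$ with coefficients in $C^\infty(\bar K,A)$ form an injective resolution of $N$. Regard $C_c$ as a bounded complex of $p$-power torsion local systems on $\partial_K$. Poincar\'e duality gives
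\[\Hom_{\bar K}(C_c,N[k])=H^k(\partial_K,\Hom(C_c,A))=\Hom(H^{2d-1-k}(\partial_K,C_c),A).\]
As $d\geq2$, it is enough to show that $H^i(\partial_K,C_c)=0$ for $i>d$.

Fix a component of $\partial_K$, and let $P\subset\bar K$ be the closure of its fundamental group. By the first claim of Lemma \ref{lem:top}, this component contributes
\[H^i(P,C_c)=\varinjlim_{P\subset\bar K'\subset\bar K}H^i_c(\Sh_{K'},\QQ_p/\ZZ_p).\]
Now $P$ lies in the image of a conjugate of the ad\`elic Borel subgroup. So for almost all good $\ell$ it lies in the image of a $K_\ell$-conjugate of $K'_0(\ell)$. As in Lemma \ref{lem:top}, the limit vanishes for $i>d$.
\end{proof}

\subsection{Density of non-CM classes}
Until the end of \S\ref{ss:full}, levels are products of local subgroups of the $\GL_2(\mO_{F_w})$. Fix a finite extension $E\subset\Qpb$ of $\QQ_p$ with an embedding $\tF\to E$, and distinct positive even integers $k_\tau$. Put
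\[V=\bigotimes_{\tau\in\Sigma}(\mathrm{Sym}^{k_\tau}E^2\otimes{\det}^{-k_\tau/2})\circ\tau,\]
and choose a $\GL_2(\mO_F\otimes\ZZ_p)$-stable lattice $V^\circ\subset V$. Write $\cH_K=H^d_c(\Sh_K,V)$ and $\cH=\varinjlim\cH_K$. Let $\cH^\circ\subset\cH$ be the image of $\varinjlim H^d_c(\Sh_K,V^\circ)$. By Lemma \ref{lem:top} there is an exact sequence
\[0\to\cH^\circ\to\cH\to\Pi_V,\qquad\Pi_V:=\varinjlim H^d_c(\Sh_K,V/V^\circ)=\Pi\otimes_{\ZZ_p}V^\circ.\]

We recall three known facts.
\begin{enumerate}
\item[(a)] We have $\cH_K=H^d(\Sh_K,V)$, and $\cH\otimes_E\Qpb=\bigoplus_\pi\pi_f\otimes W_\pi$, where the $\pi$ are cuspidal and $W_\pi^{\mathrm{ss}}\cong\oInd\rho_\pi$. See \cite{Har}, \cite[\S5]{Nek} and \cite[\S4.4]{JP}.
\item[(b)] Each $\rho_\pi$ is de Rham, with weights determined by $V$, and satisfies local-global compatibility at all finite places \cite{Car,Tay,Ski}.
\item[(c)] Suppose that $\pi$ is non-CM, that is, not induced from a quadratic extension. Then the image of any open subgroup of $G_{\tF}$ under $\phi\mapsto(\rho_\pi(\tilde\tau^{-1}\phi\tilde\tau))_\tau$ has Zariski closure containing $\SL_2^\Sigma$. In particular $W_\pi\cong\oInd\rho_\pi$ is irreducible. This follows from strong irreducibility and Goursat's lemma \cite[Prop.~6.1, Prop.~2.1]{Nek}, because the differences $k_\tau+1$ of the Hodge--Tate weights are distinct; see \cite[\S3.1]{JP}.
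\end{enumerate}
Let $\cH_\nc\subset\cH$ be the non-CM part.

For $g\in G_F$, let $\sT(g)$ act on the $\pi$-part by $\tr\rho_\pi(g)$. On $\cH_K$ this operator is a limit of operators $T_w$, with $w$ outside any given finite set. The $\ZZ_p$-algebra generated by these $T_w$ in $\End(\cH_K)$ is finite, hence closed, so it contains $\sT(g)$. Thus the commutative $\ZZ_p$-algebra $\bT$ generated by the $\sT(g)$ acts on $\cH$ and preserves $\cH^\circ$.

\begin{lem}\label{lem:lift}
Let $K\to\Delta$ be a finite abelian quotient, trivial on $K\cap\mathrm Z(\mA_f)$, whose kernel $K'$ is a level. Let $\ell\equiv-1\pmod{p^n}$ be good for $K'$, and put $\Lambda=H^d_c(\Sh_{K'_0(\ell)},V^\circ)$. For each $\xi\in H^d_c(\Sh_K,V^\circ/p^n)$ there is $m\in\Lambda$ such that:
\begin{enumerate}
\item $[\Delta]m$ reduces to the pullback of $\xi$;
\item if $b$ is a polynomial over $\ZZ_p$ in the $T_w$, for $w\nmid p\ell$ at which $K'$ is hyperspecial, and $b\xi=0$, then $bm\in p^n\Lambda+\sum_{\delta\in\Delta}(\delta-1)\Lambda$.
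\end{enumerate}
\end{lem}

\begin{proof}
The covering $\Sh_{K'}\to\Sh_K$ is a $\Delta$-torsor. By Proposition \ref{prop:St}, the functor $\cL\mapsto H^d_c(\Sh_K,\St_\ell^*\otimes V^\circ\otimes\cL)$ on finitely generated $\ZZ_p[\Delta]$-modules is right exact. Its value on $\ZZ_p[\Delta]$ is $M=H^d_c(\Sh_{K'},\St_\ell^*\otimes V^\circ)$, so the trace induces an isomorphism
\[M\otimes_{\ZZ_p[\Delta]}\ZZ/p^n\cong H^d_c(\Sh_K,\St_\ell^*\otimes V^\circ/p^n).\]
Send $\xi$ to the right hand side by \eqref{eq:factor}, lift the result to $M$, and let $m$ be the image of this lift in $\Lambda$. All maps are Hecke equivariant, which gives (2). The trace followed by the pullback is $[\Delta]$, which gives (1).
\end{proof}

To move away from CM forms we use types that are congruent to the trivial character, in the manner of \cite[\S7]{Sch} and \cite{FS}. Fix a place $v_0\mid p$, with valuation ring $\mathfrak o$ and maximal ideal $\fp=(\varpi)$, and put $U^r=1+\fp^rM_2(\mathfrak o)$.

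\begin{lem}\label{lem:types}
Let $M/F$ be quadratic and $n\geq1$. For all large $r$ there are a finite cyclic quotient $U^r\to\Delta$, trivial on scalars, and a subgroup $\Delta'\subset\Delta$ of order divisible by $p^n$, with the following property. If $\pi$ is induced from $M$, then every character of $\Delta$ occurring in $\pi_{v_0}$ is trivial on $\Delta'$.
\end{lem}

\begin{proof}
If $v_0$ splits in $M$, choose $\beta\in M_2(\mathfrak o)$ with irreducible characteristic polynomial modulo $\fp$. Otherwise put $\beta=\mathrm{diag}(1,0)$. Let $\psi$ be an additive character trivial on $\fp$ but not on $\mathfrak o$, and define a character of $U^r$ by
\[\theta(1+X)=\psi(\varpi^{1-2r}\tr(\beta X)).\]
If $\theta^j\neq1$, then for some $s\geq r$ and $u\in\mathfrak o^\times$ its restriction to $U^s$ is $1+X\mapsto\psi(u\varpi^{-s}\tr(\beta X))$. We claim that such a $\theta^j$ occurs in no twist of $\pi_{v_0}$.

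If $v_0$ splits, then $\pi_{v_0}$ is a principal series. By the Iwasawa decomposition, a character of $U^s$ occurring in a twist of it has a $\GL_2(\mathfrak o)$-conjugate trivial on the upper unipotent matrices of $U^s$. Then $\beta$ would have an eigenline modulo $\fp$, which is false. If $v_0$ does not split, then $\pi_{v_0}\cong\pi_{v_0}\otimes\epsilon$ for the non-trivial quadratic character $\epsilon$ attached to $M$. By \cite[\S14.2]{BH}, an irreducible representation containing $\theta^j$ is a subquotient of a principal series whose inducing characters have a ratio that is non-trivial on $1+\fp^s$. The self-twist forces this ratio to be $\epsilon$, which is impossible for large $r$. This proves the claim.

For large $r$, squaring is injective on $1+\fp^r$. So there is a smooth character $\mu$ of $F_{v_0}^\times$ such that $\theta'=\theta\cdot(\mu\circ\det)$ is trivial on the scalars of $U^r$. Put $\Delta=\theta'(U^r)$ and $\Delta'=\theta'(U^r\cap\SL_2(\mathfrak o))$. Since $\beta$ is not scalar modulo $\fp$, the order of $\Delta'$ is a power of $p$ tending to infinity with $r$. If $\theta'^j$ is non-trivial on $\Delta'$, then $\theta^j\neq1$, and the claim applies.
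\end{proof}

The next result should be compared with the rational density theorems of \cite{Pan} and \cite[\S4.2]{JP}, in which CM forms are allowed.

\begin{prop}\label{prop:dense}
The map $\cH_\nc\to\Pi_V$ is surjective. More precisely, the image of $\cH_\nc^J$ contains the image of $H^d(C^J)\otimes V^\circ$.
\end{prop}

\begin{proof}
For a finite set $S$ containing the $p$-adic places, let $\cH(S)$ be the union of the $\cH_K$ over the $J$-levels $K$ that are hyperspecial or standard Iwahori at each place outside $S$. By Lemma \ref{lem:top} and Lemma \ref{lem:lift} with $\Delta=1$, a class coming from $H^d(C^J)\otimes V^\circ$ lifts to some $\cH(S)$.

For a quadratic extension $M/F$, let $I_M\subset\bT$ be the ideal generated by the $\sT(g)$ with $g\notin G_M$. Then $I_M\cH_K$ is the sum of the $\pi$-parts with $\pi$ not induced from $M$. We claim that
\begin{equation}\label{eq:IM}
\cH(S)\subset I_M\cH(S)+\cH^\circ.
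\end{equation}
Write an element of $\cH(S)$ as $p^{-n}y$ with $y\in H^d_c(\Sh_K,V^\circ)$. Shrink $K_{v_0}$ to a group $U^r$ as in Lemma \ref{lem:types}, and apply Lemma \ref{lem:lift} to the reduction of $y$. Write $[\Delta]m=[\Delta']m'$ with $m'\in\Lambda$. Then
\[p^{-n}y\equiv p^{-n}([\Delta']-|\Delta'|)m'\pmod{\cH^\circ}.\]
The right hand side involves only characters of $\Delta$ that are non-trivial on $\Delta'$. It therefore lies in $I_M\cH(S)$, which proves \eqref{eq:IM}.

Let $M_1,\dots,M_k$ be the quadratic extensions of $F$ unramified at all finite places outside $S$. If a $\pi$ occurring in $\cH(S)$ is induced, it is induced from some $M_i$, because it has Iwahori-fixed vectors outside $S$. Since $\bT$ preserves $\cH^\circ$, repeated use of \eqref{eq:IM} gives
\[\cH(S)\subset I_{M_1}\cdots I_{M_k}\cH(S)+\cH^\circ\subset\cH_\nc^J+\cH^\circ.\qedhere\]
\end{proof}

\subsection{Partial Frobenii}\label{ss:pf}
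We define an action of $\Gp$ on $\cH_\nc$ as follows. For non-CM $\pi$, the map $\Qpb[G_\QQ]\to\End(\Indp\rho_\pi)$ is surjective by (c). We let $\sigma\in\Gp$ act on the $\pi$-part as any element of $\Qpb[G_\QQ]$ with the same image as $\sigma$. This involves no choice, so it is defined over $E$. The action extends that of $G_\QQ$, is continuous at each level, commutes with $\mathrm G(\mA_f)$ and $\bT$, and is of type $\sT$.

Call an operator on $\cH_\nc$ \emph{integral} if it preserves $\cH_\nc\cap\cH^\circ$. By Proposition \ref{prop:dense}, integral operators act on $\Pi_V$.

\begin{thm}[Nekov\'a\v r]\label{thm:Nek}
Let $K$ be a sufficiently small level, $\ell$ a good prime, and $\phi\in G_{\tF}$ a geometric Frobenius at a place above $\ell$. There are commuting endomorphisms $\Phi_v$, $v\mid\ell$, of $H^d_c(\Sh_K,\cL)$ with product $\phi$. They are functorial in the modules $\cL$ on which $K$ acts through $K_p$, and they commute with the Hecke operators away from $p\ell$. On $\cH_K$ they satisfy $\Phi_v^2-T_v\Phi_v+\ell S_v=0$.
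\end{thm}

\begin{proof}
The partial Frobenius morphisms of the special fibre and their congruence relation are in \cite[Appendix]{Nek}; see \cite[\S1]{LZ} for a summary. The morphism indexed by $v$ divides an abelian variety by the $v$-part of the kernel of Frobenius. It is finite and compatible with the tower of levels prime to $\ell$, which gives the functoriality. The special and generic fibres have the same cohomology, because the toroidal boundary is a relative normal crossings divisor.
\end{proof}

\begin{prop}\label{prop:open}
The ring $\bT[G_{\tF}^\Sigma]$ acts by integral operators. Its action on $\Pi_V=\Pi\otimes V^\circ$ commutes with $\End_{\ZZ_p}(V^\circ)$.
\end{prop}

\begin{proof}
Fix a small level $K$. Call $\phi\in G_{\tF}$ regular if it has $2^d$ distinct eigenvalues on $W_\pi$ for each of the finitely many non-CM $\pi$ of level $K$. By (c), the regular elements form a dense open subset. So the regular Frobenius elements at good primes are dense in $G_{\tF}$.

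Let $\phi$ be one of them. Then $\tilde\tau^{-1}\phi\tilde\tau$ is a Frobenius at a place $v(\tau)\mid\ell$, and $\tau\mapsto v(\tau)$ is a bijection. On the $\pi$-part of $\cH_K$, both $(\Phi_{v(\tau)})_\tau$ and $((\tilde\tau^{-1}\phi\tilde\tau)_\tau)_\tau$ are commuting families with product $\phi$. Corresponding members are killed by the same quadratic polynomial. By regularity these polynomials have distinct roots, and a choice of one root of each is determined by the product. As at the end of \cite[\S3.2]{JP}, the two families are therefore equal.

It follows that for $g\in G_{\tF}$, the operator $g_\tau$ on $\cH_K\cap\cH_\nc$ is a limit of partial Frobenii. Likewise each $\sT(g)$, $g\in G_F$, is a limit of Hecke operators. The approximating operators act on $H^d_c(\Sh_K,V^\circ)$, so the limits are integral.

Now let $\alpha\in\End_{\ZZ_p}(V^\circ)$ and $\xi\in\Pi_V$. Represent $\xi$ and $\alpha\xi$ by non-CM classes $p^{-n}y$ and $p^{-n}y'$, with $y,y'\in H^d_c(\Sh_K,V^\circ)$. Shrink $K$ so that it acts trivially on $V^\circ/p^n$, and so that the class $\alpha y-y'\in H^d_c(\Sh_K,V^\circ/p^n)$ dies in $H^d_c(\Sh_K,V/V^\circ)$. The approximating operators at this level are functorial in the coefficients, so they preserve this relation. Hence so do their limits.
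\end{proof}

\subsection{The full plectic group}\label{ss:full}
Let $I\subset\bT$ be the ideal generated by $\sT(xyz)-\sT(xzy)$ for $x,y,z\in G_{\tF}$. By (c) and Lemma \ref{lem:matrix}, no non-CM system of eigenvalues vanishes on $I$. Hence
\begin{equation}\label{eq:unit}
\text{for each $K$, some element of $I$ acts on $\cH_K\cap\cH_\nc$ as a power of $p$.}
\end{equation}
Let $\sigma$ be one of the generators $g_\tau$ ($g\in G_F$) or $s_{\tau\tau'}$ of $\Gp$. By \eqref{eq:type},
\begin{equation}\label{eq:cond}
\text{for each $a\in I$, the operator $a\sigma$ on $\cH_\nc$ comes from $\bT[G_{\tF}^\Sigma]$.}
\end{equation}

\begin{prop}\label{prop:hartogs}
Every element of $\Gp$ is integral.
\end{prop}

\begin{proof}
If $d=2$, then $\tF=F$ and $\Gp$ is generated by $G_F^\Sigma$ and $G_\QQ$, so we are done. Assume $d\geq3$, and let $\sigma$ be a generator as above. Let $y\in H^d_c(\Sh_K,V^\circ)$ have image $x\in\cH_\nc$. We must show that $\sigma x\in\cH^\circ$.

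Choose $a_0\in I$ acting on $\cH_K\cap\cH_\nc$ as $p^{n_0}$, and let $p^c$, with $c\geq1$, kill the torsion of $H^d_c(\Sh_K,V^\circ)$. Put $a=p^ca_0$ and $n=n_0+c$.

Let $S$ consist of the places above $p$ and those where $K$ is not hyperspecial. For $v\in S$, the irreducible representations with a non-zero $K_v$-fixed vector lie in finitely many Bernstein components. By (b) we can therefore choose $(F'_v)$ and $h$ so that the first two conditions of Proposition \ref{prop:aux} hold for every $\pi$ in $\cH$ having such vectors at all $v\in S$. Let $w_i$ and $\Delta_i$ be given by that proposition.

Impose Iwahori level at $w_1$ and $w_2$. Map the resulting level onto $\Delta=\Delta_1\times\Delta_2$ by the ratios of the diagonal entries, and let $K'$ be the kernel. Choose $\ell$ as in Lemma \ref{lem:lift} and put $K''=K'_0(\ell)$. Let $\delta_i$ be a diagonal matrix at $w_i$ lifting a generator of $\Delta_i$. The commutative ring $R=\bT[\delta_1,\delta_2]$ preserves $\cH^\circ$ and commutes with $\sigma$. By (b), the joint eigensystems of $\bT$ and $\Delta$ on $\cH_{K''}$, including the CM ones, form a family as in Proposition \ref{prop:aux}. So there are $a_1,a_2\in IR$ with
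\begin{equation}\label{eq:norm}
a_i\equiv[\Delta_i]\pmod{p^nR}\qquad\text{on }\cH_{K''}.
\end{equation}

Let $b_0$ be a polynomial in the $T_w$, away from $p$ and the level $K''$, which acts on $\cH_{K''}$ as $a_0$. Then $b=p^cb_0$ satisfies $by=p^ny$, by the choice of $c$. Lemma \ref{lem:lift}, applied to the reduction of $y$, gives $m,m_1,m_2\in H^d_c(\Sh_{K''},V^\circ)$ with
\[y\equiv[\Delta_1][\Delta_2]m,\qquad bm\equiv(\delta_1-1)m_1+(\delta_2-1)m_2\pmod{p^n}.\]
Let $\xi,\mu,\mu_1,\mu_2\in\Pi_V$ be the images of $p^{-n}y,p^{-n}m,p^{-n}m_1,p^{-n}m_2$. By \eqref{eq:norm} and $[\Delta_i](\delta_i-1)=0$,
\[\xi=a_1a_2\mu,\qquad a\mu=(\delta_1-1)\mu_1+(\delta_2-1)\mu_2,\qquad a_i(\delta_i-1)\mu_i=0.\]

For $r\in IR$, the operator $r\sigma$ is integral by \eqref{eq:cond} and Proposition \ref{prop:open}. Let $\sigma_r$ be the induced operator on $\Pi_V$. It satisfies $\sigma_rr'=\sigma_{rr'}$ for $r'\in R$. Therefore
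\[\sigma_a\xi=\sigma_{a_1a_2}a\mu=\sigma_{a_2}a_1(\delta_1-1)\mu_1+\sigma_{a_1}a_2(\delta_2-1)\mu_2=0.\]
But $\sigma_a\xi$ is the image of $\sigma ap^{-n}x=\sigma x$. Thus $\sigma x\in\cH^\circ$.
\end{proof}

\begin{thm}\label{thm:Pi}
There is a unique action of $\Gp$ on $\Pi$ for which $\cH_\nc\to\Pi\otimes V^\circ$ is equivariant. It is smooth, extends the action of $G_\QQ$, and commutes with $\cG$.
\end{thm}

\begin{proof}
Propositions \ref{prop:dense} and \ref{prop:hartogs} give an action on $\Pi_V$ extending that of $G_\QQ$ and commuting with $\mathrm G(\mA_f^p)$. It is smooth because $\cH^\circ\cap\cH_K$ is open in $\cH_K$.

Let $\sigma$ be a generator and $\alpha\in\End_{\ZZ_p}(V^\circ)$. By \eqref{eq:unit}, each element of $\Pi_V$ has the form $a\xi$ with $a\in I$. By \eqref{eq:cond} and Proposition \ref{prop:open}, $\alpha$ commutes with $a$ and with $\sigma a$. Hence $\alpha\sigma a\xi=\sigma a\alpha\xi=\sigma\alpha a\xi$. So $\sigma$ commutes with $\End_{\ZZ_p}(V^\circ)$, and it comes from a unique operator on $\Pi$.

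Finally let $g\in\mathrm G(\QQ_p)$, and choose $c$ with $p^cgV^\circ\subset V^\circ$. The operator $p^cg$ on $\cH_\nc$ commutes with $\sigma$ and induces $g\otimes p^cg$ on $\Pi\otimes V^\circ$. Hence $(\sigma g-g\sigma)\otimes p^cg=0$. By Proposition \ref{prop:dense}, $\Pi$ is divisible, so $1\otimes p^cg$ is surjective. Thus $\sigma g=g\sigma$ on $\Pi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:top}, $C$ has cohomology in degrees $0,\dots,d$. We lift $\tau_{\geq j}C$ from $D^b(\cG)$ to $D^b(\cG\times\Gp)$ by descending induction on $j$. The case $j=d$ is Theorem \ref{thm:Pi}. Let $j<d$, and let $N$ be a direct sum of copies of $H^j(C)$. Proposition \ref{prop:orth} gives
\[\Hom_\cG(\tau_{>j}C,N[k])\cong\Hom_\cG(\tau_{\leq j}C,N[k-1]).\]
This vanishes for $k<1-j$. For $k=1-j$ it is identified with $\Hom_\cG(H^j(C),N)$ by the connecting morphism $\kappa:\tau_{>j}C\to H^j(C)[1-j]$. So $\kappa$ lifts by Lemma \ref{lem:transport}(2), and the fibre of the lift is a lift of $\tau_{\geq j}C$. At $j=0$ we obtain a lift $C^{plec}$ of $C$.

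Let $\Gamma$ be $G_\QQ$ or $\Gp$, and let $X,X'\in D^b(\cG\times\Gamma)$ both restrict to $C$ over $\cG$. By Proposition \ref{prop:orth} and Lemma \ref{lem:transport}(1), applied to all shifts of $X$, there are no non-zero morphisms of any degree from $X$ to $\tau_{<d}X'$. Hence
\begin{equation}\label{eq:rigid}
\Hom_{\cG\times\Gamma}(X,X')=\Hom_{\cG\times\Gamma}(H^d(X),H^d(X')).
\end{equation}
Taking $\Gamma=G_\QQ$, we see that $C^{plec}$ restricts canonically to $C$ with its given Galois action.

By Proposition \ref{prop:bdry} and \eqref{eq:triangle}, the morphism $C\to C_\partial$ also satisfies the hypotheses of Lemma \ref{lem:transport}(2). So it lifts uniquely, and the uniqueness for $\Gamma=G_\QQ$ shows that the lift is compatible with the given Galois action. Its fibre is a lift of $C_c$.

We turn to (1). Elements of $\Gp$ and of the centre of $\cG$ act on \eqref{eq:finite} through the ring $\End_\cG(C)$, which equals $\End_\cG(\Pi)$ by Proposition \ref{prop:orth}. On the $\pi$-part of $\cH_\nc$, the operator $\mathsf D(g)$ is $\det\rho_\pi(g)$, so $g_\tau+\mathsf D(g)g_\tau^{-1}$ is $\tr\rho_\pi(g)$. Thus all the identities asserted in (1) hold on $\cH_\nc$. They then hold on $\Pi$, and hence in $\End_\cG(C)$.

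For (2), take $J=\GL_2(\mO_{F_v})$. The operators $g_\tau-1$, for $g$ in inertia at $v$, and $\sT(\Fr_v)-T_v$ act on $H^i(\Sh_K,\cL)$ through endomorphisms of $C^J$. By adjunction, Proposition \ref{prop:orth} and Lemma \ref{lem:top},
\[\End_{\bar K/\bar J}(C^J)=\Hom_{\bar K}(C^J,C)=\Hom_{\bar K}(H^d(C^J),\Pi).\]
So it suffices to check that they kill the image of $H^d(C^J)$ in $\Pi$. This follows from Proposition \ref{prop:dense}, since they kill $\cH_\nc^J$.

Finally, consider any lift satisfying (1) and (2). By continuity and Chebotarev's theorem, the $\pi$-part of $\cH_K\otimes_E\Qpb$ is of type $\tr\rho_\pi$. By Lemma \ref{lem:morita}, the action on $\cH_\nc$ is then the one defined in \S\ref{ss:pf}. The map $\cH_\nc\to\Pi\otimes V^\circ$ is equivariant, by the functoriality of \eqref{eq:finite} in $K$ and $\cL$. So the action on $\Pi$ is that of Theorem \ref{thm:Pi}, and \eqref{eq:rigid} gives the uniqueness.\qed

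\subsection{Proof of Theorem \ref{thm:B}}
By Theorem \ref{thm:main}, $\tilde H^d(K^p)$ and the groups $H^d(\Sh_{K^pK_p},\ZZ/p^n)$ are of type $\sT$. For each vector $x$ the map $g\mapsto\sT(g)x$ is continuous, and $\sT(\Fr_v)=T_v$ for $v\notin S$. By Chebotarev's theorem, $\sT=\tr\rho$ on the $\lambda_\rho$-eigenspace. In the same way $\sT=\tr\rho_\fm$ on the localizations at $\fm$; here $\rho_\fm$ exists by \cite[Th.~4.1]{JP} and \cite[Th.~2.22]{Che}. Parts (1) and (3) now follow from Lemma \ref{lem:morita}.

For (2), let $\ell$ be a good prime not below $S$, and let $i<d$. For $v\mid\ell$, let $\nu_v$ be the operator on $H^i(\Sh_{K_0(\ell)},\ZZ/p^n)$ given by the trace to hyperspecial level at $v$, followed by pullback. The operator $\prod_v(\ell+1-\nu_v)$ comes from an endomorphism of $\ZZ[\PP^1(\mO_F/\ell)]$ that factors through $\St_\ell$. So it vanishes by Proposition \ref{prop:St}. Composing with pullback and trace along the second degeneracy map $\Sh_{K_0(\ell)}\to\Sh_K$, we find that
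\[\prod_{v\mid\ell}\bigl((\ell+1)^2-T_v^2S_v^{-1}\bigr)\]
kills $H^i(\Sh_K,\ZZ/p^n)$ for all $K=K^pK_p$ and all $n$. Hence it kills $\tilde H^i(K^p)$.

It remains to show that $\lambda_\rho$ does not vanish on all these elements. If it did, Chebotarev's theorem would give
\[\prod_{\tau\in\Sigma}\bigl(\tr\mathrm{ad}^0\rho(\tilde\tau^{-1}\phi\tilde\tau)-1-\varepsilon(\phi)-\varepsilon(\phi)^{-1}\bigr)=0\qquad\text{for all }\phi\in G_{\tF}.\]
Choose an open subgroup whose image in $\GL_2^\Sigma\times\GL_1$ has connected Zariski closure. One of the factors vanishes identically on it. So the semisimple representation $\mathrm{ad}^0\rho$ is isomorphic to $1\oplus\varepsilon\oplus\varepsilon^{-1}$ on an open normal subgroup of $G_F$. The $\varepsilon$-eigenline is then $G_F$-stable. It is spanned by a matrix $X$ with $\det X=\varepsilon^2\det X$, so $X$ is nilpotent. The kernel of $X$ is a $G_F$-stable line, contrary to the irreducibility of $\rho$.\qed

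\end{document}
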